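\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\begin{document}
\title{Chromatic numbers of spheres and spherical codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the number of measurable colors needed for a high-dimensional sphere of radius $R$ when the distance 1 is forbidden. For every $R\ge\sqrt3/2$ we prove a lower bound in terms of spherical codes. It matches the upper bound given by random colorings, unless the Chabauty--Shannon--Wyner bound for codes can be improved exponentially. In particular, the chromatic number of $\R^n$ times the kissing number is at least $(3-o(1))^n$. For $R$ near $\sqrt3/2$ we show that the dependence on codes cannot be removed.
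\end{abstract}

\section{Introduction}

For a subset $X$ of Euclidean space, the \emph{chromatic number} $\chi(X)$ is the least number of parts in a partition of $X$ such that no part contains two points at distance 1. Requiring measurable parts gives the \emph{measurable chromatic number} $\chi_m(X)$.

Frankl and Wilson \cite{FW} proved that $\chi(\R^n)$ grows exponentially, and Erd\H{o}s asked for the base of this growth. For a long time it was only known to lie between $1.239$ \cite{Ra1} and $3$ \cite{LR}. Recently Davies \cite{Da} showed that $\chi(\R^n)=\chi_m(\R^n)$ for $n\ge4$ and that
$$(2+o(1))^n\le\chi(\R^n)\le\left(\frac{3\sqrt3}{2}+o(1)\right)^n.$$
In \cite{Da2} the upper base is also credited to Hoffman. Davies conjectured that one of the two bases is the true one.

Let $S^n_R\subset\R^{n+1}$ be the sphere of radius $R>1/2$. Its chromatic number tends to infinity with $n$ by a theorem of Lov\'asz \cite{Lo}, and does so exponentially by a theorem of Raigorodskii \cite{Ra2}. Coverings by caps \cite{Ro} give the upper bound $(2R+o(1))^n$. Prosanov \cite{Pr} improved it for $R>\sqrt5/2$, and Bikeev, Voronov and Raigorodskii \cite{BVR} obtained a further improvement. For $R=1/\sqrt2$ the base $2R$ is exact for measurable colorings, by the recent proof of the double cap conjecture \cite{Ib}.

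We consider the radii $R\ge\sqrt3/2$. Beyond this value a color class can consist of exponentially many caps, and one has to know how well such caps can be packed. Let $M(n,\theta)$ be the largest size of a \emph{spherical code}, that is, of a set of unit vectors in $\R^n$ with pairwise angles at least $\theta$. For $\theta\le\pi/2$ a greedy choice gives the Chabauty--Shannon--Wyner bound (see \cite{Wy})
\begin{equation}\label{wy}
M(n,\theta)\ge\left(\frac1{\sin\theta}+o(1)\right)^n.
\end{equation}
No exponential improvement of (\ref{wy}) is known.

Put $w=\sin(\theta/2)$ and call $\theta\le\pi/2$ \emph{admissible} if $w\ge(4R^2-1)^{-1/2}$. Define
$$b(R,\theta)=\sqrt{1-\frac1{4R^2w^2}}+\frac1w\sqrt{1-\frac1{4R^2}},\qquad
y(R)=\max_{\theta\ \mathrm{admissible}}b(R,\theta)\sin\theta .$$
Our main result is the following.

\begin{theorem}\label{t1}
Let $R\ge\sqrt3/2$ and let $\theta$ be admissible. A measurable subset of $S^n_R$ without distance 1 has density at most $M(n,\theta)\,(b(R,\theta)-o(1))^{-n}$. Hence
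$$\chi_m(S^n_R)\ge\frac{(b(R,\theta)-o(1))^n}{M(n,\theta)}.$$
\end{theorem}

It should be compared with the bound given by the random construction of \cite{Da,BVR}. We claim no novelty for that construction, and we prove the bound only because we need it in this form.

\begin{theorem}\label{t2}
For $R\ge\sqrt3/2$ we have $\chi_m(S^n_R)\le(y(R)+o(1))^n$.
\end{theorem}

\begin{corollary}\label{c1}
Let $R\ge\sqrt3/2$. If (\ref{wy}) is an equality at an angle where the maximum defining $y(R)$ is attained, then $\chi_m(S^n_R)=(y(R)+o(1))^n$.
\end{corollary}

A measurable coloring of space is measurable on almost every sphere of a given radius. Letting $R\to\infty$ and using $\chi(\R^n)=\chi_m(\R^n)$, we get a statement about arbitrary colorings.

\begin{corollary}\label{c2}
For $0<\theta\le\pi/2$ we have $\chi(\R^n)\,M(n,\theta)\ge(1+1/w-o(1))^n$. In particular, the kissing number $\tau_n=M(n,\pi/3)$ satisfies
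$$\chi(\R^n)\,\tau_n\ge(3-o(1))^n.$$
If $\tau_n=(2/\sqrt3+o(1))^n$, then $\chi(\R^n)=(3\sqrt3/2+o(1))^n$.
\end{corollary}

Thus an exponentially better coloring would give an exponentially better code. The exact values in these corollaries are conditional, and on spheres we treat only measurable colorings. The inequalities are unconditional. For example, $M(n,\pi/2)=2n$, so the base for $R=1$ lies between $1.931$ and $1.949$. The Kabatiansky--Levenshtein bound \cite{KL} at $\theta=82^\circ$ gives $\chi(\R^n)\ge2.44^n$ for large $n$, which rules out the base 2 in Davies's conjecture.

One may ask whether codes are really needed to determine these numbers. Our last result shows that they are. Put
$$d(R)=\limsup_{n\to\infty}\frac1n\ln\frac{(2R)^n}{\chi_m(S^n_R)},\qquad
\mathcal R(u)=\limsup_{n\to\infty}\frac1n\ln M(n,\arccos u).$$
By (\ref{wy}) and \cite{KL}, $u^2/2\le\mathcal R(u)=O(u^2\ln(1/u))$ as $u\downarrow0$. To our knowledge it is open whether the logarithm can be removed.

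\begin{theorem}\label{t3}
Let $\tau=\sqrt{4R^2-1}-\sqrt2$. As $R\downarrow\sqrt3/2$,
$$\left(\frac13-o(1)\right)\tau^2\le d(R)\le\left(\frac12+o(1)\right)\tau^2 .$$
The constant $\frac12$ can be replaced by a smaller one if and only if $\mathcal R(u)=O(u^2)$.
\end{theorem}

Section 2 explains the method, and Section 3 collects notation and the results we quote. Theorem \ref{t1} is proved in Section 4, and Theorems \ref{t2} and \ref{t3} in Section 5.

\section{Summary of the technique}

Suppose first that a set in $\R^n$ consists of blocks of diameter less than 1 at mutual distances greater than 1. Keleti, Matolcsi, de Oliveira Filho and Ruzsa \cite{KMOR} bounded the density of such sets by the isodiametric and Brunn--Minkowski inequalities. These inequalities show that the unit neighborhood of a block is at least $3^n$ times larger than the block. A point lies in at most $\tau_n$ of the neighborhoods, so the density is at most $\tau_n/3^n$. Counting overlaps of enlarged bodies in this way goes back to Blichfeldt \cite{Bl}.

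A general set without distance 1 need not have blocks. Two of its pieces may be far apart for typical pairs of points and yet close for exponentially rare pairs, and these rare pairs are the ones produced by the argument above. Our main step, Proposition \ref{cont}, excludes this. We parametrize a piece by a Gaussian vector and pass from typical pairs to rare ones by increasing a correlation parameter. The exponential moments of the inner product are analytic in this parameter, with bounds independent of the dimension. A neighborhood of the forbidden value carries almost no mass, and analytic continuation then shows that no mass can cross it.

Three standard tools support this step. They are the Gegenbauer expansion, used for distance-avoiding sets in \cite{DP}, the transport proof of the Brunn--Minkowski inequality \cite{Mc}, and dependent random choice \cite{FS}.

\section{Preliminaries}

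After scaling and shifting the dimension by one, we work on the unit sphere $S\subset\R^n$ with its probability measure $\mu$. Define $\psi$ by $\sin\psi=1/(2R)$. The forbidden inner product is $t=\cos2\psi\in[1/3,1)$. A cap of angular radius $\phi\le\pi/2$ has measure $(\sin\phi+o(1))^n$. If $\sin\gamma=\sin\psi/w$, then
\begin{equation}\label{bb}
b(R,\theta)=\cos\gamma+\frac{\cos\psi}{w}=\frac{\sin(\psi+\gamma)}{\sin\psi},
\end{equation}
and $\theta\le\pi/2$ is admissible exactly when $w\ge\tan\psi$, that is, when $\psi+\gamma\le\pi/2$. Note that $b(R,\theta)\sin\theta\le2(1+w)\sqrt{1-w^2}\le3\sqrt3/2$.

Let $\omega_n$ be the volume of the unit ball, and let $\Gamma$ be the centered Gaussian measure on $\R^n$ with covariance $I/n$. Where $|g|=1+o(1)$, its density is $(1+o(1))^n/\omega_n$. Put
$$P_rf(g)=\int f\big(rg+\sqrt{1-r^2}\,g'\big)\,d\Gamma(g').$$
This operator multiplies Hermite polynomials of degree $k$ by $r^k$. It therefore extends analytically to a contraction of $L^2(\Gamma)$ for complex $|r|<1$. We write \emph{whp} for ``with probability tending to 1 as $n\to\infty$''.

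\begin{lemma}[Brenier \cite{Br}, McCann \cite{Mc}]\label{bre}
For a probability measure $f\,d\Gamma$ with bounded $f$, there is a convex function $\varphi$ whose gradient $B$ maps $\Gamma$ to $f\,d\Gamma$. The absolutely continuous part $\nabla^2\varphi$ of its Hessian satisfies, almost everywhere,
$$f(B(g))\det\nabla^2\varphi(g)=e^{n(|B(g)|^2-|g|^2)/2}.$$
\end{lemma}

\begin{lemma}[Nelson \cite{Ne}]\label{nel}
For $0\le r\le1$ we have $\int u\,P_rv\,d\Gamma\le\|u\|_{1+r}\|v\|_{1+r}$, with norms taken with respect to $\Gamma$.
\end{lemma}

\begin{lemma}[two-constants theorem, see \cite{Ran}]\label{two}
Let $0<r_0<1$. There is a continuous function $\omega$ on the open unit disc, vanishing on $[0,r_0]$, with the following property. If $\Phi$ is analytic in the disc, $|\Phi|\le L$ with $L\ge1$, and $|\Phi|\le1$ on $[0,r_0]$, then $|\Phi(z)|\le L^{\omega(z)}$.
\end{lemma}

\section{Proof of Theorem 1}

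Write $b=b(R,\theta)$ and $M=M(n-1,\theta)$. Suppose that the theorem fails. Then there is $\delta>0$ such that, for infinitely many $n$, some measurable set $A\subset S$ avoids the inner product $t$ and satisfies
\begin{equation}\label{hyp}
\mu(A)\ge M\,(e^{3\delta}/b)^n .
\end{equation}
We pass to subsequences freely and take $n$ large. By (\ref{wy}),
\begin{equation}\label{low}
Mb^{-n}\ge(3\sqrt3/2+o(1))^{-n},
\end{equation}
so $\mu(A)\ge3^{-n}$. Fix $\rho=e^{-\delta}$ and $\Lambda=4/\sin\psi$. A measurable subset of $A$ is \emph{large} if its measure is at least $\Lambda^{-n}$.

Two points of $A$ are \emph{close} if their inner product exceeds $t$, and \emph{distant} otherwise. For $D,D'\subset A$, let $c(D,D')$ be the proportion of close pairs in $D\times D'$.

\subsection{Pairs near the forbidden distance}

\begin{proposition}\label{gap}
For every $L>1$ there is $\eta>0$ such that, for large $n$, the pairs $(x,x')\in A\times A$ with $|\ip{x}{x'}-t|\le\eta$ have measure at most $L^{-n}$.
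\end{proposition}

\begin{proof}
Our estimate will not depend on $A$, so by inner regularity we may take $A$ compact. Let $F(u)$ be the probability that a random pair of unit vectors with inner product $u$ lies in $A\times A$. By compactness, $F$ vanishes in a neighborhood of $t$.

Let $G^n_k$ be the Gegenbauer polynomials for $S$, with $G^n_k(1)=1$. We use three classical facts \cite{Mu}. First, $F=\sum a_kG^n_k$ with $a_k\ge0$ and $\sum a_k=\mu(A)$. Second, $(G^n_k)'=\frac{k(k+n-2)}{n-1}G^{n+2}_{k-1}$. Third,
$$G^N_l(u)=c_N\int_{-1}^1\big(u+i\xi\sqrt{1-u^2}\big)^l(1-\xi^2)^{(N-4)/2}d\xi,\qquad c_N\le\sqrt N .$$

Put $j=\lfloor n/4\rfloor$, $N=n+2j$ and $l=k-j\ge0$. The second fact gives
$$|(G^n_k)^{(j)}|\le\left(\frac{(l+2n)^2}{n-1}\right)^j|G^N_l|.$$
For $l\le n$ we use $|G^N_l|\le1$. For $l>n$ we use
$$\big|u+i\xi\sqrt{1-u^2}\big|^l\le e^{-l(1-u^2)(1-\xi^2)/2}\le\left(\frac{4j}{l(1-u^2)(1-\xi^2)}\right)^{2j}.$$
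Since $2j\le(N-4)/2$, this yields $|G^N_l(u)|\le2\sqrt N\,\big(n/(l(1-u^2))\big)^{2j}$. In both cases $|(G^n_k)^{(j)}(u)|\le(Cn)^j$ for $|u|\le(1+t)/2$, where $C$ depends only on $t$.

Hence $F$ is $j$ times continuously differentiable on this interval and $|F^{(j)}|\le(Cn)^j$. Taylor's formula at $t$ gives $F(u)\le(Cn|u-t|)^j/j!\le(C'|u-t|)^j$, and it remains to take $\eta$ small.
\end{proof}

\begin{proposition}\label{drc}
There is a constant $\kappa>0$ with the following property. If $D,D'$ are large and $c(D,D')\ge1/n$, then there is a set $H\subset S$ containing at least an $n^{-\kappa}$ fraction of each of them, with $c(D\cap H,D'\cap H)\ge1-1/n$.
\end{proposition}

\begin{proof}
By Proposition \ref{gap}, for a fixed $\eta>0$ at least a $1/(2n)$ fraction of $D\times D'$ has inner product above $t+\eta$. A random hemisphere contains a pair with inner product $u$ with probability $q(u)=(\pi-\arccos u)/(2\pi)$. Put $q_0=q(t)$ and $q_1=q(t+\eta)$. Let $H$ be the intersection of $k$ independent hemispheres, where $k=O(\ln n)$ is such that $(q_1/q_0)^k\ge4n^2$.

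Let $U$ be the fraction of $D\times D'$ lying in $H\times H$, and let $V$ be the fraction that lies there and is distant. Then $\E(U-nV)\ge q_1^k/(2n)-nq_0^k\ge q_1^k/(4n)\ge n^{-\kappa}$. Choose $H$ with $U-nV\ge n^{-\kappa}$.
\end{proof}

\subsection{Gaussian coordinates}

For a large set $C$, let $B_C$ be the map of Lemma \ref{bre} from $\Gamma$ to $\Gamma$ conditioned on the cone over $C$. Then $T_C=B_C/|B_C|$ maps $\Gamma$ to the uniform measure on $C$, and $|B_C(g)|$ has the same law as $|g|$. Define
$$m_C=P_\rho B_C .$$
We have $\int|m_C-P_\rho T_C|\,d\Gamma\le\int\big||g|-1\big|\,d\Gamma=o(1)$.

\begin{proposition}\label{vol}
Let $\mu(C)\ge(\sigma-o(1))^n$ with $\sigma>0$, and put $s=\rho\sigma$. There is a set of \emph{regular} vectors $g$, of $\Gamma$-measure $1-o(1)$, on which
$$|g|=1+o(1),\qquad|m_C(g)|\le1+o(1),\qquad\ip{m_C(g)}{g}\ge s-o(1).$$
For fixed $a\ge0$ and $a'>0$, the map $g\mapsto a\,m_C(g)+a'g$ sends the restriction of $\Gamma$ to this set to a measure with density at most $(as+a'-o(1))^{-n}/\omega_n$.
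\end{proposition}

\begin{proof}
The first two estimates hold whp by the preceding remarks. The map $m_C$ is the gradient of a smooth convex function. The singular part of the Hessian of $\varphi$ is nonnegative, so $\nabla m_C\succeq\rho P_\rho\nabla^2\varphi$. By concavity of $\det^{1/n}$, Lemma \ref{bre} and Jensen's inequality,
$$(\det\nabla m_C)^{1/n}\ge\rho\,\mu(C)^{1/n}\exp\Big(\tfrac12P_\rho\big(|B_C|^2-|g|^2\big)\Big)\ge s-o(1)\quad\text{whp}.$$
Restrict to the vectors satisfying these three estimates. The map $a\,m_C+a'g$ is strictly monotone, hence injective. By Minkowski's determinant inequality its Jacobian is at least $(as+a'-o(1))^n$. This proves the density bound.

Finally, fix $\e>0$ and take $a=1$, $a'=1/\e$. If $\ip{m_C(g)}{g}\le s-\e$, then $|m_C(g)+a'g|^2\le(s+a')^2-1+o(1)$. By the density bound such vectors have exponentially small measure. Discard them, and let $\e$ tend to zero slowly.
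\end{proof}

Since this holds for every sequence of sets $C$, the errors are uniform in $C$.

Let $(C_i)$ be a finite family of large sets. Call a random pair $(i,g)$ \emph{spread} if its law is at most a constant $K\ge1$, independent of $n$, times the product of the uniform law on the indices and $\Gamma$. The next statement is the main step. Its proof is given in Subsection 4.5.

\begin{proposition}\label{cont}
Let $(C_i)$ and $(D_j)$ be finite families of large sets. Let $(i,g)$ and $(j,h)$ be spread pairs with an arbitrary joint law. Given these pairs, choose $X\in C_i$ and $Y\in D_j$ uniformly and independently.

If $X,Y$ are close whp, then $\ip{m_{C_i}(g)}{m_{D_j}(h)}\ge t-o(1)$ whp.

If $X,Y$ are distant whp, then $\ip{m_{C_i}(g)}{m_{D_j}(h)}\le t+o(1)$ whp.
\end{proposition}

\subsection{Construction of blocks}

Call $D\subset A$ a \emph{cluster} if $c(D,D)\ge1-1/n$. Remove clusters from $A$ one at a time until half of its measure is gone. At each step choose a cluster whose measure is at least half of the supremum available. Intersections with open caps of radius $\psi$ are clusters, so every removed cluster has measure at least $3^{-n}(\sin\psi-o(1))^n$.

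Sort the removed clusters into $O(n)$ dyadic classes by measure. One class consists of $N$ clusters with measures in $[v,2v)$, where $Nv\ge\mu(A)/O(n)$. Call them \emph{blocks}, and let $W$ be their union. All of $W$ was available when the first block was removed, so every cluster in $W$ has measure at most $4v$. Proposition \ref{drc} with $D=D'$ now gives
\begin{equation}\label{max}
D\subset W,\quad\mu(D)>4n^\kappa v\quad\Longrightarrow\quad c(D,D)<1/n .
\end{equation}
We may assume that $v^{1/n}\to\sigma>0$. With $s=\rho\sigma$, inequality (\ref{hyp}) gives
\begin{equation}\label{num}
Ns^n\ge Mb^{-n}e^{2\delta n+o(n)} .
\end{equation}

Two blocks $C,C'$ are \emph{neighbors} if $c(C,C')\ge1/n$. In particular, each block is its own neighbor. A block is \emph{crowded} if it has more than $4n^{2\kappa}$ neighbors.

In each of the two cases below we choose a family $(C_i)$ of at least $N/2$ disjoint large sets. Let $i$ be uniform, let $g$ be independent with law $\Gamma$, and write $m=m_{C_i}(g)$. Along a subsequence, $(|m|^2,\ip mg)$ converges in law. We will choose a point $(Q,p)$ in the support of the limit. By Proposition \ref{vol}, $s\le p\le\sqrt Q\le1$. Define $\zeta$ by $\sin\zeta=s/\sqrt Q$.

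\medskip
\emph{Case 1: at least half of the blocks are not crowded.} Let $(C_i)$ be these blocks. They are clusters, so Proposition \ref{cont} for the pairs $(i,g)$ and $(i,-g)$ gives $\ip{m}{m^-}\ge t-o(1)$ whp, where $m^-=m_{C_i}(-g)$. By Proposition \ref{vol}, $\ip{m-m^-}{g}\ge2s-o(1)$ whp. Therefore
$$|m|^2+|m^-|^2=2\ip m{m^-}+|m-m^-|^2\ge2t+4s^2-o(1)\quad\text{whp}.$$
As $m$ and $m^-$ have the same law, we can choose $Q\ge t+2s^2$.

Define acute angles by $\cos2\psi_0=t/Q$ and $\sin\gamma_0=\sin\psi_0/w$. Then $\zeta\le\psi_0\le\psi$, so by (\ref{bb})
$$\frac{\sin(\zeta+\gamma_0)}{\sin\zeta}=\cos\gamma_0+\sin\gamma_0\cot\zeta\ge\cos\gamma_0+\frac{\cos\psi_0}{w}\ge b .$$
In this case put $M_0=M$.

\medskip
\emph{Case 2: at least half of the blocks are crowded.} Apply Proposition \ref{drc} to each crowded block and the union of its neighbors. We obtain a subset $C_i$ of the block and a set $D_i\subset W$ with
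$$\mu(C_i)=n^{-\kappa}v,\qquad\mu(D_i)>4n^\kappa v,\qquad c(C_i,D_i)\ge1-1/n .$$
To get equality in the first condition, keep the points with the fewest distant partners in $D_i$. By (\ref{max}), $c(D_i,D_i)<1/n$.

Put $m'=m_{D_i}(-g)$. Apply Proposition \ref{cont} first to $(i,g),(i,-g)$ with the families $(C_i),(D_i)$, and then to $(i,-g),(i,-g)$ with the family $(D_i)$ twice. We get $\ip m{m'}\ge t-o(1)$ and $|m'|^2\le t+o(1)$ whp. By Proposition \ref{vol}, the component of $m$ along $g$ and the component of $m'$ along $-g$ are at least $s-o(1)$. Applying the Cauchy--Schwarz inequality to the remaining components, we find for any choice of $(Q,p)$ that
$$t\le\sqrt{(Q-s^2)(t-s^2)}-s^2,\qquad\text{and so}\qquad s^2(Q+3t)\le t(Q-t).$$
Thus $u=t/Q<1$ and $\cot^2\zeta\ge(1+u)^2/(u(1-u))$. Define $\gamma_0$ by $\cos\gamma_0=\sqrt u$. Then
$$\frac{\sin(\zeta+\gamma_0)}{\sin\zeta}\ge\sqrt u+\frac{1+u}{\sqrt u}\ge2\sqrt2>\frac{3\sqrt3}2 .$$
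In this case put $M_0=1$.

\medskip
Since $\sin\zeta\ge s$, in both cases (\ref{low}) and (\ref{num}) give
\begin{equation}\label{many}
N\sin^n(\zeta+\gamma_0)\ge M_0\,e^{2\delta n+o(n)} .
\end{equation}

\subsection{Counting blocks around a point}

Fix $\gamma_1\in(0,\gamma_0)$ with $\sin(\zeta+\gamma_1)\ge e^{-\delta/2}\sin(\zeta+\gamma_0)$. Let $\sin\phi=p/\sqrt Q$. If $\gamma_1+\phi<\pi/2$, put
$$a=\frac{\cos(\gamma_1+\phi)}{\sqrt Q\cos\phi},\qquad a'=\frac{\sin\gamma_1}{\cos\phi}.$$
Otherwise put $a=0$ and $a'=1$. Either way $as+a'\ge\sin(\zeta+\gamma_1)$, since for the first choice
$$as+a'=\cos\gamma_1\sin\zeta+\sin\gamma_1\,\frac{1-\sin\phi\sin\zeta}{\cos\phi}$$
and $1-\sin\phi\sin\zeta\ge\cos\phi\cos\zeta$.

Consider the point $z=am+a'g$. If $|g|=1$, $|m|^2=Q$ and $\ip mg=p$, then $|z|=1$ and the angle between $z$ and $m$ is $\gamma_2=\min(\gamma_1,\pi/2-\phi)<\gamma_0$.

Fix a small $\e>0$. Condition on the event that $g$ is regular and that $|m|^2$ and $\ip mg$ are within $\e$ of $Q$ and $p$. Its probability is bounded away from zero. If $\e$ is small, then $|z|\le e^{\delta/4}$ on this event. Hence, with conditional probability at least $1/2$, the point $z$ lies where its density is at least $e^{-\delta n/4}/(2\omega_n)$. Condition on this as well. The resulting pair $(i,g)$ is spread. By Proposition \ref{vol} and (\ref{many}), for every index $i_0$,
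\begin{equation}\label{atom}
\Prob(i=i_0\mid z)\le\frac{e^{\delta n/4+o(n)}}{N(as+a')^n}\le\frac{e^{-\delta n}}{M_0}.
\end{equation}
Below, $\e'$ denotes errors that are arbitrarily small when $\e$ is small and $n$ is large.

\medskip
\emph{Case 1.} Sample $z$, and then take $2M$ independent samples of $(i,g)$ from the conditional law given $z$. Project their vectors $m$ onto $z^\perp$. Among any $M+1$ projections, two have inner product at least $\cos\theta$ times the product of their lengths. So we can greedily match at least half of the samples into such pairs.

Choose a matched sample $(i,g)$ uniformly at random, and let $(j,h)$ be its partner. Each has law at most twice the law of one sample, so both are spread. By (\ref{atom}), the probability that $C_i$ and $C_j$ are neighbors is at most $2\cdot2M\cdot4n^{2\kappa}e^{-\delta n}/M=o(1)$. Uniform points of $C_i$ and $C_j$ are therefore distant whp. On the other hand,
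$$\ip{m_{C_i}(g)}{m_{C_j}(h)}\ge Q(\cos^2\gamma_2+\sin^2\gamma_2\cos\theta)-\e'=Q(1-2w^2\sin^2\gamma_2)-\e'.$$
Since $Q(1-2w^2\sin^2\gamma_0)=t$, the right side exceeds $t$ by a positive constant when $\e$ is small. This contradicts Proposition \ref{cont}.

\medskip
\emph{Case 2.} Take $\lceil5n^{2\kappa}\rceil$ independent samples given $z$. By (\ref{atom}) their indices are distinct whp, and then (\ref{max}) applies to the union of their sets $C_i$. These sets have equal measure. By symmetry, the first two samples $(i,g)$ and $(j,h)$ satisfy $\E\,c(C_i,C_j)=o(1)$. Proposition \ref{cont} gives $\ip{m_{C_i}(g)}{m_{C_j}(h)}\le t+o(1)$ whp. But this inner product is bounded, and its expectation given $z$ is
$$\big|\E(m\mid z)\big|^2\ge Q\cos^2\gamma_2-\e'.$$
Since $Q\cos^2\gamma_0=t$, this is again a contradiction for small $\e$. Theorem \ref{t1} follows.

\subsection{Proof of Proposition 4}

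We first move one of the two points. Let $(i,g)$ be spread with constant $K$. Let $Y$ be any random point of $A$ on the same probability space, with law at most $K\Lambda^n\mu$. Let $g'$ have law $\Gamma$ and be independent of $(i,g,Y)$. Fix a sign $\epsilon_0=\pm1$ and put
$$X_r=T_{C_i}\big(rg+\sqrt{1-r^2}\,g'\big),\qquad Z_r=\epsilon_0(\ip{X_r}{Y}-t).$$
Call $r\in[0,\rho]$ \emph{good} if $\Prob(Z_r>0)\to0$. We claim that if $0$ is good, then so is $\rho$.

\medskip
\emph{Step 1: a gap.} Given $(i,g,Y)$, the vector $rg+\sqrt{1-r^2}\,g'$ has density at most $(1-r^2)^{-n/2}e^{n|g|^2/2}$ with respect to $\Gamma$. The event $|g|\le2$ holds whp. On this event, $(X_r,Y)$ has density at most $K\Lambda^{2n}e^{2n}(1-\rho^2)^{-n/2}$ with respect to $\mu\times\mu$. By Proposition \ref{gap} there is $\eta\in(0,1)$ such that
\begin{equation}\label{nogap}
\Prob(|Z_r|\le\eta)\to0\qquad\text{for all }r\in[0,\rho].
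\end{equation}

\emph{Step 2: exponential moments.} For fixed $\beta>0$ put $\Phi(r)=\E e^{\beta Z_r}$ and $L=\sqrt K e^{2\beta}$. Let $\xi$ be a standard Gaussian vector, with covariance $I$, and let $f_\xi(x)=e^{\sqrt\beta\ip\xi x-\beta/2}$. For unit vectors, $\E_\xi f_\xi(x)f_\xi(x')=e^{\beta\ip x{x'}}$. Let $k(i,g)\le K$ be the density of $(i,g)$ with respect to the product law. For fixed $i$ and $\xi$ define
$$u(g)=k(i,g)\,\E\big(f_\xi(\epsilon_0Y)\mid i,g\big),\qquad v(g)=f_\xi(T_{C_i}(g)).$$
Writing $\E'$ for the average over $\xi$ and a uniform index $i$, we have
$$\Phi(r)=e^{-\epsilon_0\beta t}\,\E'\!\int u\,P_rv\,d\Gamma,\qquad\E'\|u\|_2^2\le Ke^\beta,\qquad\E'\|v\|_2^2=e^\beta .$$
Hence $\Phi$ extends analytically to the unit disc, with $|\Phi|\le L$.

If $r$ is good, then $\limsup_n\Phi(r)\le1$, because $Z_r\le2$. In the other direction,
\begin{equation}\label{crit}
\text{if }\limsup_n\Phi(r)\le L^{\eta/4}\text{ for every }\beta,\text{ then }r\text{ is good}.
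\end{equation}
Indeed, Markov's inequality gives $\limsup_n\Prob(Z_r>\eta)\le K^{\eta/8}e^{-\beta\eta/2}$. Let $\beta\to\infty$ and use (\ref{nogap}).

\medskip
\emph{Step 3: small correlations.} Put $\lambda=2r/(1+r)$, so that $\|u\|_{1+r}\le\|u\|_1^{1-\lambda}\|u\|_2^\lambda$, and likewise for $v$. Since $u,v\ge0$, we have $\int u\,P_0v\,d\Gamma=\|u\|_1\|v\|_1$. Lemma \ref{nel} and H\"older's inequality for $\E'$ give
$$\Phi(r)\le\Phi(0)^{1-\lambda}L^\lambda .$$
By (\ref{crit}), every $r\le\min(\rho,\eta/8)$ is good.

\medskip
\emph{Step 4: continuation.} Let $r_0>0$ be the supremum of those $r\le\rho$ for which all points of $[0,r]$ are good. For fixed $\beta$, the functions $\Phi$ form a normal family as $n$ varies. Every limit function has modulus at most $L$ on the disc and at most $1$ on $[0,r_0]$. By Lemma \ref{two}, $\limsup_n\Phi(r)\le L^{\omega(r)}$, where $\omega$ does not depend on $\beta$. Near $r_0$ we have $\omega\le\eta/4$. By (\ref{crit}), a neighborhood of $r_0$ in $[0,\rho]$ consists of good points. So $r_0=\rho$ and $\rho$ is good, as claimed.

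\medskip
Now take the pairs of the proposition, and put $Y_r=T_{D_j}(rh+\sqrt{1-r^2}\,h')$ with a further independent $h'$ of law $\Gamma$. The pair $(X_0,Y_0)$ has the law of the two points in the hypothesis. The laws of $X_r$ and $Y_r$ are at most $K\Lambda^n\mu$.

Apply the claim to $X_r$ with the partner $Y_0$, and then to $Y_r$ with the partner $X_\rho$. We find that $X_\rho,Y_\rho$ are close whp, or distant whp, as in the hypothesis. The expectation of the bounded variable $\ip{X_\rho}{Y_\rho}$ given $(i,g,j,h)$ is $\ip{P_\rho T_{C_i}(g)}{P_\rho T_{D_j}(h)}$. Whp this differs from $\ip{m_{C_i}(g)}{m_{D_j}(h)}$ by $o(1)$, and the proposition follows.

\section{Proofs of Theorems 2 and 3}

Both proofs use one construction. Fix a small $\e>0$ and a finite set $X\subset S$. For $c\in X$, take the cap of radius $\psi-\e$ around $c$. For every other $c'\in X$ put $e=(c-c')/|c-c'|$, and delete from the cap the points $x$ with $\ip xe<\sin\psi+\e$. Let $E$ be the union of the remaining pieces, which are disjoint.

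Consider the open $\e$-neighborhoods of the pieces. Two points in the same neighborhood are at distance less than $2\sin\psi$, and two points in different ones are at distance greater than $2\sin\psi$. So the neighborhood of $E$ avoids the inner product $t$. The sphere has an $\e/2$-net of size $e^{O(n)}$, which $O(n/\mu(E))$ random rotations of $E$ cover with positive probability. Their neighborhoods then cover $S$. Consequently, if on average at least half of each cap survives, the number of measurable colors needed is at most
\begin{equation}\label{col}
\frac{1}{|X|}\left(\frac1{\sin(\psi-\e)}+o(1)\right)^n .
\end{equation}

Write a point of the cap as $x=c\cos\phi+g\sin\phi$, where $g\perp c$ is a unit vector and $0\le\phi\le\psi$. Put $a_1=\ip ce=|c-c'|/2$ and $a_2=\max(0,-\ip ge)$. If $c'$ deletes $x$, then
\begin{equation}\label{del}
a_1\cos\psi-a_2\sin\psi\le\sin\psi+\e .
\end{equation}

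\subsection{Random centers}

Since $c'=c-2a_1e$, the distance from $c'$ to the plane spanned by $c$ and $g$ is at most $2a_1\sqrt{1-a_1^2-a_2^2}$. Write $(a_1,a_2)=w(\sin r,\cos r)$ with $0\le r\le\pi/2$ and $w=\sin(\theta/2)$. This bound becomes $\sin\theta\sin r$.

For $\e=0$, condition (\ref{del}) says that $w\sin(r-\psi)\le\sin\psi$. If $w\ge\tan\psi$, it gives $r\le\psi+\gamma\le\pi/2$. The product $\sin\theta\sin(\psi+\gamma)$ decreases for $\theta\ge\pi/2$. If $w<\tan\psi$, then $\sin\theta\sin r$ is at most the value of this product at $w=\tan\psi$, where $\psi+\gamma=\pi/2$. By (\ref{bb}), the distance is always at most $y(R)\sin\psi$.

Fix $h>y(R)\sin\psi$. By compactness, for small $\e$ the distance is at most $h$ whenever (\ref{del}) holds. The unit vectors within distance $h$ of a two-dimensional subspace have measure at most $h^{n-2}$. Let $X$ consist of $\lceil h^{2-n}/2\rceil$ independent random points. Then every point of every cap survives with probability at least $1/2$. Applying (\ref{col}) and letting $\e\downarrow0$ and $h\downarrow y(R)\sin\psi$ proves Theorem \ref{t2}.

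\subsection{Radii near $\sqrt3/2$}

We have $\cot\psi=\sqrt2+\tau$. If $\cos\theta=u$, then $1/w=\sqrt{2/(1-u)}$, and the admissible values form an interval $0\le u\le\sqrt2\,\tau+O(\tau^2)$. On this interval $\cos(\psi+\gamma)=\tau-u/\sqrt2+O(\tau^2)$. By (\ref{bb}),
$$\ln\frac{2R}{b(R,\theta)}=\frac12\left(\tau-\frac u{\sqrt2}\right)^2+O(\tau^3).$$
Also $-\ln\sin\theta=u^2/2+O(\tau^4)$. The minimum of $\frac12(\tau-u/\sqrt2)^2+\frac12u^2$ is $\tau^2/3$. So Theorems \ref{t2} and \ref{t1} give, for every admissible $u$,
$$\frac{\tau^2}3+O(\tau^3)\le d(R)\le\mathcal R(u)+\frac12\left(\tau-\frac u{\sqrt2}\right)^2+O(\tau^3).$$
Taking $u=0$ proves the inequalities of Theorem \ref{t3}. If $\mathcal R(u)\le Ku^2$, take $u=\lambda\tau$ instead. The resulting constant $K\lambda^2+\frac12(1-\lambda/\sqrt2)^2$ is less than $\frac12$ for small $\lambda>0$.

For the converse, let $X$ be a code with inner products at most $u$. Then $a_1\ge a_0=\sqrt{(1-u)/2}$. Suppose that
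$$\alpha=\frac{a_0\cot\psi-1}{\sqrt{1-a_0^2}}=\tau-\frac u{\sqrt2}+O(\tau^2+u^2)$$
is positive. The projection of $e$ onto $c^\perp$ has length $\sqrt{1-a_1^2}$. So (\ref{del}) forces $g$ to have inner product at least $\alpha-O(\e)$ with a fixed unit vector of $c^\perp$. Each $c'$ therefore deletes at most an $e^{-n(\alpha^2/2-O(\e))}$ fraction of the cap. Half of every cap survives if $|X|$ is at most half the reciprocal of this fraction. Applying (\ref{col}) to a subset of an optimal code and letting $\e\downarrow0$, we get
$$d(R)\ge\min\big(\mathcal R(u),\alpha^2/2\big).$$
If $\mathcal R(u_k)/u_k^2\to\infty$ for some $u_k\downarrow0$, choose $R$ so that $\tau^2=\min(\mathcal R(u_k),u_k)$. Then $\tau\to0$ and $u_k=o(\tau)$, so $d(R)\ge(\frac12-o(1))\tau^2$ along this sequence. This proves Theorem \ref{t3}.

\end{document}
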